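\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}

\title{Monotonicity of entropy in the Epstein class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The topological entropy is monotone in the quadratic family, and Smania recently extended this classical result to pure powers with any real exponent $\ell>1$.
We show that monotonicity holds throughout the Epstein class, the infinite-dimensional class of unimodal maps whose inverse branches are Herglotz functions up to sign.
Every such map, whatever the shape of its critical point, lies on an explicit full family in which periodic critical orbits unfold transversally and the entropy is monotone.
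It follows that the level sets of the entropy in the Epstein class are connected, for every real critical order.
\end{abstract}
\maketitle

\section{Introduction}
Kneading theory was developed by Milnor and Thurston~\cite{MT}.
We call a $C^1$ map $f:[0,1]\to[0,1]$ \emph{unimodal} if $f(0)=f(1)=0$ and $f$ is strictly increasing on $[0,c]$ and strictly decreasing on $[c,1]$, for some $c\in(0,1)$.
Its \emph{kneading sequence} has $j$-th letter $L$, $C$ or~$R$ according as $f^j(c)$ is smaller than, equal to or larger than~$c$, and it ends at the first~$C$.
Two sequences are compared at their first difference, by $L<C<R$ if the common prefix contains an even number of letters~$R$, and by the opposite order otherwise.

For $f(x)=4x(1-x)$, the kneading sequence and the topological entropy of $af$ are non-decreasing in~$a$.
This is due to Douady, Hubbard, Sullivan, Milnor and Thurston, see~\cite{MT,dMvS}, and Tsujii~\cite{Ts} derived it from a transversality inequality.
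These proofs, and their extensions in \cite{RvS,LSvS}, use holomorphic dynamics.
Monotonicity fails for general unimodal maps \cite{Zd,NY,Ko,Br}.
It has been conjectured since the 1990s for symmetric concave maps with negative Schwarzian derivative, see~\cite{BvS}, but even the case $f(x)=1-|2x-1|^\ell$ with real $\ell>1$ was settled only recently, by Smania~\cite{Sm}.
(See also~\cite{BR} and the comments on it in~\cite{Sm}.)

For spaces of dimension greater than one, Milnor's form of the monotonicity problem asks whether the level sets of the entropy are connected.
For real polynomials with real critical points, this was proved by Milnor and Tresser~\cite{MTr} in degree three and by Bruin and van Strien~\cite{BvS} in general.

We solve both forms of the problem in the class of maps that comes from renormalization theory \cite{Ep,Su}.
Let $\varphi_0$ and $\varphi_1$ be the increasing and the decreasing inverse branch of a unimodal map~$f$.
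We say that $f$ is in the \emph{Epstein class} if $\varphi_0$ and $-\varphi_1$ extend holomorphically from $(0,f(c))$ to $(\mathbb{C}\setminus\mathbb{R})\cup(0,f(c))$ and map the upper half-plane into itself.
This is wider than the usual definition, since we assume neither symmetry nor a power law at~$c$.
The class contains all unimodal restrictions of real polynomials with only real critical points, the maps $a(1-|2x-1|^\ell)$, and their renormalizations.

Let $\mathcal{E}$ be the set of maps in the Epstein class with $f(c)=1$.
Every map in the Epstein class can be written in a unique way as
\begin{equation} \label{e:fam1}
f_a = \frac{a f}{a+(1-a)f}, \qquad f\in\mathcal{E},\quad 0<a\le1.
\end{equation}
Let $\mathcal{E}^*$ be the set of $f\in\mathcal{E}$ whose inverse branches extend holomorphically to $\mathbb{C}\setminus[1,\infty)$.
For these maps, we also consider
\begin{equation} \label{e:fam2}
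f_a = af, \qquad f\in\mathcal{E}^*,\quad 0<a\le1.
\end{equation}
In both families, $a$ is the critical value.
Our main result is the following.

\begin{theorem} \label{t:mono}
In every family \eqref{e:fam1} and in every family \eqref{e:fam2}, the kneading sequence, the number of laps of each iterate and the topological entropy of~$f_a$ are non-decreasing in~$a$.
Each finite kneading sequence of a unimodal map occurs for exactly one~$a$.
\end{theorem}

Since $1-|2x-1|^\ell\in\mathcal{E}^*$, Theorem~\ref{t:mono} contains the monotonicity theorem of~\cite{Sm}.
(The density of hyperbolicity, also proved there, is not considered here.)
All maps in~$\mathcal{E}^*$ are concave and have negative Schwarzian derivative, so we obtain the above conjecture on an infinite-dimensional set of maps, without the symmetry assumption.
We do not prove it in full, see Remark~\ref{r:limit}.

We say that $f$ has \emph{order}~$\ell$ if $(f(c)-f(x))/|x-c|^\ell$ has a finite positive limit as $x\to c$.

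\begin{theorem} \label{t:conn}
Let $\mathcal{U}$ be the Epstein class, or the set of its maps of a given real order $\ell>1$, with the topology of uniform convergence.
Then every level set of the topological entropy in~$\mathcal{U}$ is connected, and the set of maps in~$\mathcal{U}$ with a given finite kneading sequence is contractible.
\end{theorem}

For quadratic-like maps, Lyubich~\cite{Ly} showed by complex methods that the hybrid classes have codimension one and are transversal to the quadratic family.
For real orders, Eckmann and Epstein~\cite{EE} found an invariant cone of perturbations at the period doubling fixed point.
Theorems~\ref{t:mono} and~\ref{t:conn} rest on the fact that Tsujii's inequality holds at every map of the Epstein class with a periodic critical point.

\begin{theorem} \label{t:trans}
Let $f_a$ be as in \eqref{e:fam1} or~\eqref{e:fam2}.
If $c$ has minimal period~$n$ under~$f_a$, then
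\[
\frac{\partial_a \big(f_a^n(c)\big)}{(f_a^{n-1})'(a)} > 0.
\]
\end{theorem}

This quotient is a sum of inverse derivatives along the critical orbit, with terms of both signs.
We take from Smania~\cite{Sm} the idea of stopping such a sum when the orbit first falls below its initial point, and of differentiating it with respect to that point.
He controls the derivative through the sign of the second derivative of certain iterates, which he obtains for $|x|^\ell+c$ by a long induction.
We do not use this sign.
Instead, we compare an orbit with a shifted copy of itself, by means of a quantity that is unchanged by M\"obius branches and remains non-negative under Herglotz branches (Lemmas~\ref{l:pair} and~\ref{l:key}).

\section{Proof of Theorem~\ref{t:trans}}
Fix a parameter~$a$ for which $c$ has minimal period~$n$.
We use the coordinate $y=1/x-1/a$ for \eqref{e:fam1} and $y=1-x/a$ for~\eqref{e:fam2}.
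Then $f_a$ becomes a map~$F$ with minimal value $F(d)=0$ and inverse branches
\[
g_\pm(y) = d\pm\psi_\pm(y), \qquad y\ge0.
\]
For \eqref{e:fam1}, we have
\[
d=\frac1c-\frac1a, \quad \psi_+(y)=\frac{1}{\varphi_0\big(\frac1{1+y}\big)}-\frac1c, \quad \psi_-(y)=\frac1c-\frac{1}{\varphi_1\big(\frac1{1+y}\big)},
\]
and we set $V(y)=1/a^2$.
For \eqref{e:fam2}, we have
\[
d=1-\frac ca, \quad \psi_+(y)=\frac{c-\varphi_0(1-y)}{a}, \quad \psi_-(y)=\frac{\varphi_1(1-y)-c}{a},
\]
and we set $V(y)=(1-y)/a$.
In both cases $\partial_a g_\pm=V\circ g_\pm$, and $V$ is affine and non-increasing.
We regard $F$ as defined on $g_-([0,\infty))\cup g_+([0,\infty))$.
For $k\ge0$, set
\[
R_k(y) = \sum_{j=0}^{k-1}\frac{V(F^j(y))}{(F^j)'(y)}.
\]

For $a'$ near~$a$, let $x(a')$ be the solution of $f_{a'}^{n-1}(x)=c$ with $x(a)=a$.
Its $y$-coordinate is the image of~$0$ under $n$ maps~$g_\pm$, and thus has derivative $R_n(0)$ at $a'=a$.
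Differentiating $f_{a'}^n(c)-c=f_{a'}^{n-1}(a')-f_{a'}^{n-1}(x(a'))$, we get
\begin{equation} \label{e:trans}
\frac{\partial_a \big(f_a^n(c)\big)}{(f_a^{n-1})'(a)} = 1-x'(a) = \frac{R_n(0)}{V(0)}.
\end{equation}
We have to show that $R_n(0)>0$.
This is clear for $n=1$, so let $n\ge2$ and $M=F(0)$.

As $0$ is periodic, we have $0<d\le M$ and $F(M)<M$.
Hence $F$ maps $[0,M]$ into itself, and $V>0$ on this interval.
Let $\xi$ be the fixed point of~$F$ in $(0,d)$.

Each $\psi\in\{\psi_+,\psi_-\}$ is holomorphic on $\mathbb{C}\setminus(-\infty,0]$, preserves the upper half-plane and is positive on $(0,\infty)$, with $\psi(0+)=0$.
By \cite[Theorem~6.2]{SSV}, there are $b\ge0$ and a positive measure~$\mu$ on $(0,\infty)$ such that
\begin{equation} \label{e:rep}
\psi(y) = by+\int\frac{y}{y+t}\,d\mu(t).
\end{equation}
Therefore, $\nu=-\psi''/\psi'$ satisfies
\begin{equation} \label{e:nu}
0\le\nu(y)\le 2/y.
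\end{equation}
In particular, $F$ is convex on $[d,M]$, and $F(y)<y$ for all $y\in(\xi,M]$.
Since $f'(c)=0$, we have $\psi'(0+)=\infty$, thus $\mu$ has infinite support.
The Cauchy--Schwarz inequality now gives $2\psi'\psi'''>3(\psi'')^2$, i.e., the Schwarzian derivative $S\psi$ is positive.

By an \emph{inverse branch} of~$F^m$, we mean a composition~$G$ of $m$ maps~$g_\pm$, on an interval where each of these maps is applied to positive numbers.
Then $SG>0$.
For any constant~$z$, the functions $|G'|^{-1/2}$ and $P=(G-z)\,|G'|^{-1/2}$ solve the equation $w''=-\frac12(SG)\,w$, so they are strictly concave where they are positive.
As the tangents of a concave function lie above its graph, the quantity
\[
\frac{2P'}{P} = \frac{2G'}{G-z}-\frac{G''}{G'}
\]
satisfies
\begin{align}
\frac{2P'(y)}{P(y)} &\le \frac{2}{y-\alpha} && \mbox{if $G$ is defined and larger than $z$ on $(\alpha,y]$}, \label{e:left} \\
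\frac{2P'(y)}{P(y)} &\ge \frac{-2}{\beta-y} && \mbox{if $G$ is defined and larger than $z$ on $[y,\beta)$}. \label{e:right}
\end{align}
The same argument, applied to $\psi$ with $z=\alpha=0$, yields
\begin{equation} \label{e:cut}
\nu(y)+2\psi'(y)/\psi(y)\le 2/y.
\end{equation}
We need one more consequence of~\eqref{e:rep}.

\begin{lemma} \label{l:pair}
Let $\psi\in\{\psi_+,\psi_-\}$ and $0<u<v$.
There are $\kappa\in(0,1]$, $\eta_1\in[0,2/u]$ and $\eta_2\in[0,2/v]$ such that
\begin{align*}
\nu(u)+\frac{2\psi'(u)}{\psi(u)-\psi(v)} &= (1-\kappa)\,\frac{2}{u-v}+\kappa\,\eta_1, \\
\nu(v)+\frac{2\psi'(v)}{\psi(v)-\psi(u)} &= (1-\kappa)\,\frac{2}{v-u}+\kappa\,\eta_2.
\end{align*}
\end{lemma}

\begin{proof}
The measure $\frac{t\,d\mu(t)}{(u+t)(v+t)}+b\,\delta_\infty$ has total mass $D=\frac{\psi(v)-\psi(u)}{v-u}$.
Let $\E$ denote the expectation with respect to its normalization.
Put $r=\frac{u+t}{v+t}\in[u/v,1]$, with $r=1$ at $t=\infty$, and $s=1/r$.
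By~\eqref{e:rep},
\[
\E r=\frac{\psi'(v)}{D}, \quad \E s=\frac{\psi'(u)}{D}, \quad \E(r-r^2)=\frac{(u-v)\psi''(v)}{2D}, \quad \E(s^2-s)=\frac{(u-v)\psi''(u)}{2D}.
\]
The two left-hand sides in the lemma are therefore $\frac{2(1-A)}{u-v}$ and $\frac{2(1-B)}{v-u}$, where
\[
A=\frac{\E s^2}{\E s}-\E s=\frac{\E(s-\E s)^2}{\E s}, \qquad B=\frac{\E r^2}{\E r}-\E r=\frac{\E(r-\E r)^2}{\E r}.
\]
Set $\Gamma=\E r\,\E s-1$.
Expanding the squares, we see that
\[
\Gamma=\frac{1}{\E s}\,\E\frac{(s-\E s)^2}{s}=\frac{1}{\E r}\,\E\frac{(r-\E r)^2}{r}>0.
\]
This gives $\Gamma\le A\le\frac vu\Gamma$ and $\frac uv\Gamma\le B\le\Gamma$.
We also have $A\le \E s^2/\E s\le\frac vu$ and $B\le \E r^2/\E r\le1$.
With $\kappa=\min(1,\Gamma)$, it follows that $\kappa\le A\le\frac vu\kappa$ and $\frac uv\kappa\le B\le\kappa$.
Thus we can take $\eta_1=\frac{2(A-\kappa)}{\kappa(v-u)}$ and $\eta_2=\frac{2(\kappa-B)}{\kappa(v-u)}$.
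\end{proof}

The next lemma is a form of Singer's theorem~\cite{Si}.

\begin{lemma} \label{l:singer}
Every periodic orbit in $[0,M]$ other than that of~$0$ has a multiplier of modulus greater than~$1$.
\end{lemma}

\begin{proof}
Suppose that a point~$p$ of period~$k$ contradicts the lemma.
Let $G$ be the inverse branch of~$F^{2k}$ that fixes~$p$, on its maximal interval~$J$.
Since $G'(p)\ge1$ and $(G')^{-1/2}$ is strictly concave, we have $G'>1$ on a component~$J'$ of $J\setminus\{p\}$.
The closure of~$J'$ contains a point~$w$ of the orbit of~$0$: we can take its other endpoint if $J'$ is bounded, and $w=M$ if $J'=(p,\infty)$.
Now $F^{2k}$ maps each point $y\ne p$ of the closed interval between $p$ and~$w$ strictly between $p$ and~$y$.
This contradicts the periodicity of~$w$.
\end{proof}

For $\varepsilon>0$, let $\Lambda_\varepsilon$ be the set of $y\in[0,M]$ with $F^j(y)\ge\varepsilon$ for all $j\ge0$.
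It is compact and forward invariant, and $F$ is smooth without critical points on a neighbourhood of it.
By Ma\~n\'e's theorem \cite{Ma}, see also \cite[Section~III.5]{dMvS}, such a set is hyperbolic when all its periodic orbits are repelling.
Thus Lemma~\ref{l:singer} implies that $|(F^k)'|$ grows exponentially in~$k$, uniformly on~$\Lambda_\varepsilon$, and $R_\infty=\lim_{k\to\infty}R_k$ exists and is bounded on~$\Lambda_\varepsilon$.
As usual, there is $\delta>0$ such that each $y\in\Lambda_\varepsilon$ lies, for each $k\ge0$, in an interval $U_k(y)$ that $F^k$ maps diffeomorphically onto $(F^k(y)-\delta,F^k(y)+\delta)$.
The intermediate images stay in a small neighbourhood of~$\Lambda_\varepsilon$, and the distortion is uniformly bounded.
In particular, both components of $U_k(y)\setminus\{y\}$ have length comparable to $1/|(F^k)'(y)|$.

\begin{lemma} \label{l:null}
The function $R_\infty$ is continuous on~$\Lambda_\varepsilon$, and $R_\infty(\Lambda_\varepsilon)$ has Lebesgue measure zero.
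\end{lemma}

\begin{proof}
If $G$ is the inverse branch of~$F^m$ that maps $Y=F^m(y)$ to~$y$, then
\begin{equation} \label{e:R}
R_k(y)=R_m(y)+G'(Y)\,R_{k-m}(Y) \qquad (m\le k\le\infty).
\end{equation}
For $m=1$, this gives $R_k'(y)=V'-\nu(Y)R_{k-1}(Y)+R_{k-1}'(Y)$, where $\nu$ belongs to the branch~$G$.
Hence $|R_k'|=O(k)$ on $U_k(y)$, uniformly in $y\in\Lambda_\varepsilon$.
For distinct nearby points $y,y'\in\Lambda_\varepsilon$, let $k$ be maximal with $y'\in U_k(y)$.
Then $|y-y'|$ is comparable to $1/|(F^k)'(y)|$, and $k=O(\log(1/|y-y'|))$.
By~\eqref{e:R}, we obtain $|R_\infty(y)-R_\infty(y')|=O((k+1)\,|y-y'|)$.
So $R_\infty$ is H\"older continuous with every exponent less than~$1$.

The hyperbolic set $\Lambda_\varepsilon$ contains no interval.
By compactness, there is $\delta'>0$ such that each interval of length~$2\delta$ contains an interval of length~$\delta'$ disjoint from~$\Lambda_\varepsilon$.
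Pulling these back to the intervals $U_k(y)$, we see that $\Lambda_\varepsilon$ is uniformly porous, and so has Hausdorff dimension less than~$1$.
Then $R_\infty(\Lambda_\varepsilon)$ also has dimension less than~$1$.
\end{proof}

Consider now the compact set
\[
K=\{y\in[0,M]:\,F^j(y)\ge y\ \mbox{for all}\ j\ge1\},
\]
which has minimum~$0$ and maximum~$\xi$.
We call the components of $[0,M]\setminus K$ \emph{gaps}.
For $y\notin K$, let $m\ge1$ be minimal with $F^m(y)<y$.
Then $F^j(y)>y$ for $0<j<m$, since equality would imply $y\in K$.
Thus $m$ is constant on each gap, and we call it the \emph{time} of the gap.
The map $F^{m-1}$ is a diffeomorphism on the gap and $R_m$ is smooth there.
The map $F^m$ has at most one critical point in the gap, which is also its only possible zero there.
The last gap is $(\xi,M]$, with time~$1$.

Let $(p,q)$ be any other gap, with time~$m$.
By continuity, $F^m$ fixes $p$ and~$q$.
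As $F^m(y)<y$ on the gap, Lemma~\ref{l:singer} shows that $\lambda_q=(F^m)'(q)>1$, and that $\lambda_p=(F^m)'(p)<-1$ if $p>0$.
By~\eqref{e:R},
\begin{equation} \label{e:ends}
R_m(q)=\Big(1-\frac1{\lambda_q}\Big)R_\infty(q), \qquad R_m(p)=\Big(1+\frac1{|\lambda_p|}\Big)R_\infty(p)\quad\mbox{if}\ p>0.
\end{equation}
Moreover,
\begin{equation} \label{e:above}
F^j(y)\ge q \quad\mbox{for all}\ y\in(p,q),\ 0<j<m.
\end{equation}
Indeed, $F^j(y)$ is larger than~$y$ and falls below itself in less than $m$ steps, so it is not in the gap.

\begin{lemma} \label{l:key}
Let $0\le\sigma<\xi$, and assume that $R_\infty>0$ on $K\cap(\sigma,\xi]$.
If a gap with time~$m$ meets $(\sigma,M]$, then $R_m$ is positive and non-increasing on it.
\end{lemma}

\begin{proof}
Set $\Phi_k(y,\eta)=\eta\,R_k(y)-R_k'(y)$, which is affine in~$\eta$.
We have $\Phi_0=0$ and $\Phi_1(y,\eta)=\eta V(y)-V'$.
With the notation of~\eqref{e:R},
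\begin{equation} \label{e:Phi}
\Phi_k(y,\eta)=\Phi_m(y,\eta)+\Phi_{k-m}\Big(Y,\ \eta\,G'(Y)-\frac{G''(Y)}{G'(Y)}\Big).
\end{equation}
We prove the following two statements by induction on $k\ge1$.
\begin{itemize}
\item[(A$_k$)]
The lemma holds for gaps with time~$k$.
\item[(B$_k$)]
Let $y\in[0,M]$ and $z=F^k(y)>0$.
If $F^j(y)>\max(\sigma,z)$ for all $0\le j<k$, then $\Phi_k(y,\eta)\ge0$ for $0\le\eta\le 2/(y-z)$.
\end{itemize}
Both hold for $k=1$, since $R_1=V$ is positive and non-increasing.
Let $k\ge2$, and assume that they hold for all smaller indices.
By \eqref{e:Phi} and~\eqref{e:nu},
\begin{equation} \label{e:decr}
-R_k'(y)=\Phi_k(y,0)=-V'+\Phi_{k-1}\big(F(y),\nu(F(y))\big)\ge0
\end{equation}
whenever $F(y)$ satisfies the hypothesis of~(B$_{k-1}$).
If $(p,q)$ is a gap with time~$k$ and $q>\sigma$, then \eqref{e:above} shows that this is the case for all $y\in(p,q)$ with $F^k(y)\ne0$.
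Hence $R_k$ is non-increasing on $(p,q]$, and $R_k(q)>0$ by~\eqref{e:ends}.
This proves~(A$_k$).

Now let $y$ and $z$ be as in~(B$_k$).
Write $y_j=F^j(y)$ and $\phi_j(\eta)=\Phi_{k-j}(y_j,\eta)$ for $0\le j\le k$.
The points $y_0,\ldots,y_k$ are distinct because $y_k$ is smaller than all the others.
We have $\phi_k=0$ and, by the induction hypothesis,
\begin{equation} \label{e:ind}
\phi_j(\eta)\ge0 \quad\mbox{for}\ 0<j<k,\ 0\le\eta\le 2/(y_j-z).
\end{equation}
Since $\phi_0(0)\ge0$ by~\eqref{e:decr}, it remains to show that $\phi_0\big(\frac{2}{y-z}\big)\ge0$, and we may assume that $R_k(y)<0$.

The point $y$ lies in a gap with time $m\le k$.
By~(A$_m$), we have $R_m(y)>0$, thus $m<k$, and $\Phi_m(y,\eta)\ge0$ for all $\eta\ge0$.
Let $Y=y_m\in(z,y)$, let $G$ be the inverse branch of~$F^m$ with $G(Y)=y$, and let $P=(G-z)\,|G'|^{-1/2}$.
From \eqref{e:R} and~\eqref{e:Phi}, we get
\begin{equation} \label{e:step}
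G'(Y)\,R_{k-m}(Y)<0 \qquad\mbox{and}\qquad \phi_0\Big(\frac2{y-z}\Big)\ge\phi_m\Big(\frac{2P'(Y)}{P(Y)}\Big).
\end{equation}

Assume first that $G'(Y)>0$.
If the left endpoint of the gap is positive, then $F^m$ is decreasing near it, and so has a zero between it and~$y$.
Otherwise, this endpoint is~$0$ and $F^m(0)=0$.
In both cases, $G$ is defined on $(0,Y]$ and takes values in the gap, which gives $G(w)>w$ for $w\in(0,Y]$.
By~\eqref{e:left}, we have $2P'(Y)/P(Y)\le2/(Y-z)$.
As $R_{k-m}(Y)<0$, the function $\phi_m$ is decreasing, and \eqref{e:step} and \eqref{e:ind} yield $\phi_0\big(\frac2{y-z}\big)\ge\phi_m\big(\frac2{Y-z}\big)\ge0$.

Assume now that $G'(Y)<0$.
For $0\le j<m$, let $G_j$ be the inverse branch of~$F^{m-j}$ with $G_j(Y)=y_j\ge y$.
We claim that all $G_j$ are defined and larger than~$Y$ on $[Y,y]$.
If not, let $w\in(Y,y]$ be minimal such that $G_j(w)=Y$ for some~$j$.
Then $F^{m-j}$ maps $[Y,y_j]$ diffeomorphically onto $[Y,w]\subseteq[Y,y_j]$, and all intermediate images lie in $[Y,M]$.
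So $[Y,M]$ contains a periodic orbit with a multiplier of modulus at most~$1$, contradicting Lemma~\ref{l:singer}.
By the claim and~\eqref{e:right}, we have $2P'(Y)/P(Y)\ge2/(Y-y)$.
This time $\phi_m$ is increasing, while $\phi_0$ is decreasing.
Therefore,
\[
\phi_0\Big(\frac2{y-z}\Big)\ge\phi_m\Big(\frac2{Y-y}\Big) \qquad\mbox{and}\qquad \phi_0\Big(\frac2{y-z}\Big)\ge\phi_0\Big(\frac2{y-Y}\Big).
\]
It suffices to show that the sum of the two right-hand sides is non-negative.
This sum is~$X_0$, where
\[
X_j=\phi_j\Big(\frac{2}{y_j-y_{m+j}}\Big)+\phi_{m+j}\Big(\frac{2}{y_{m+j}-y_j}\Big), \qquad 0\le j\le k-m.
\]

We have $X_{k-m}\ge0$ by~\eqref{e:ind}.
Let $0\le j<k-m$, and suppose that $X_{j+1}\ge0$.
Write $\{j+1,m+j+1\}=\{i,i'\}$, with $u=y_i<v=y_{i'}$.
Apply \eqref{e:Phi}, for a single step, to both terms of~$X_j$.
The two terms $\Phi_1$ add up to
\[
2\,\frac{V(y_j)-V(y_{m+j})}{y_j-y_{m+j}}-2V'=0.
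\]
If $y_j$ and $y_{m+j}$ lie on different sides of~$d$, we obtain
\[
X_j=\phi_i\Big(\nu(u)+\frac{2\psi'(u)}{\psi(u)+\tilde\psi(v)}\Big)+\phi_{i'}\Big(\tilde\nu(v)+\frac{2\tilde\psi'(v)}{\psi(u)+\tilde\psi(v)}\Big),
\]
where $(\psi,\tilde\psi)$ is $(\psi_+,\psi_-)$ or $(\psi_-,\psi_+)$ and $\tilde\nu=-\tilde\psi''/\tilde\psi'$.
By \eqref{e:nu} and~\eqref{e:cut}, the arguments lie in $[0,2/u]$ and $[0,2/v]$ respectively, thus $X_j\ge0$ by~\eqref{e:ind}.
If $y_j$ and $y_{m+j}$ lie on the same side of~$d$, then Lemma~\ref{l:pair} and \eqref{e:ind} give
\begin{align*}
X_j &= \phi_i\Big(\nu(u)+\frac{2\psi'(u)}{\psi(u)-\psi(v)}\Big)+\phi_{i'}\Big(\nu(v)+\frac{2\psi'(v)}{\psi(v)-\psi(u)}\Big) \\
&= (1-\kappa)\,X_{j+1}+\kappa\,\big(\phi_i(\eta_1)+\phi_{i'}(\eta_2)\big)\ge0.
\end{align*}
Hence $X_0\ge0$, and (B$_k$) holds.
\end{proof}

Next we show that $R_\infty>0$ on $K\setminus\{0\}$.
We have $R_\infty(\xi)=V(\xi)/(1+1/|F'(\xi)|)>0$, and $K\cap[\varepsilon,\xi]\subseteq\Lambda_\varepsilon$ for all $\varepsilon>0$.
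If the assertion is false, then Lemma~\ref{l:null} provides a largest $\sigma\in K\cap(0,\xi)$ with $R_\infty(\sigma)\le0$.
By Lemma~\ref{l:key} and~\eqref{e:ends}, each gap $(p,q)\subseteq[\sigma,\xi]$ satisfies
\begin{equation} \label{e:ratio}
R_\infty(p)\ge\frac{1-1/\lambda_q}{1+1/|\lambda_p|}\,R_\infty(q)>0.
\end{equation}
If $m$ is the time of this gap, then $F^m$ is not monotone on $[p,q]$, so $q\notin U_m(p)$ and $p\notin U_m(q)$.
It follows that $1/|\lambda_p|+1/\lambda_q=O(q-p)$, and the sum of these numbers over all gaps in $[\sigma,\xi]$ is finite.

Let $t\in(0,R_\infty(\xi))\setminus R_\infty(\Lambda_\sigma)$, and let $p$ be the largest point of $K\cap[\sigma,\xi]$ with $R_\infty(p)\le t$.
By continuity, $p$ is the left endpoint of a gap $(p,q)$ with $R_\infty(p)<t<R_\infty(q)$.
By Lemma~\ref{l:null}, the intervals $(R_\infty(p),R_\infty(q))$ thus cover almost all of $(0,R_\infty(\xi))$.
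Together with~\eqref{e:ratio}, this gives
\[
\int_0^{R_\infty(\xi)}\frac{dt}{t}\ \le \sum_{(p,q)\subseteq[\sigma,\xi]}\log\frac{1+1/|\lambda_p|}{1-1/\lambda_q}<\infty,
\]
a contradiction.
Therefore, Lemma~\ref{l:key} applies with $\sigma=0$.

Finally, $0$ has minimal period~$n$ and $F'(d)=0$.
For small $y>0$, we thus have $F^n(y)<y<F^j(y)$ for all $0<j<n$.
So there is a gap $(0,q)$ with time~$n$.
As $R_n$ is continuous at~$0$, and positive and non-increasing on this gap, we obtain that $R_n(0)>0$.
By~\eqref{e:trans}, Theorem~\ref{t:trans} is proved.

\begin{remark} \label{r:limit}
Apart from the concavity of~$\psi_\pm$ and the sign of~$S\psi_\pm$, the representation~\eqref{e:rep} was used only in Lemma~\ref{l:pair}.
This lemma does not extend to all concave maps with negative Schwarzian derivative.
Indeed, it implies that $B\le A$, which means that $\psi'(u)\psi'(v)(v-u)^2/(\psi(v)-\psi(u))^2$ does not increase when $u$ and~$v$ are translated to the right.
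Letting $v\to u$, we see that $S\psi$ has to be non-increasing.
For this reason, our argument leaves the general conjecture open.
\end{remark}

\section{Proof of Theorem~\ref{t:mono}}
Theorem~\ref{t:trans} implies monotonicity in the usual way, cf.\ \cite{Ts,LSvS,Sm}.
Let $k_N(a)$ be the kneading sequence of~$f_a$, cut after $N$ letters.
If $k_N(a)$ does not contain~$C$, then $k_N$ is constant near~$a$.
Suppose that its $n$-th letter is~$C$.
The first $n-1$ letters are constant near~$a$, and $(f_a^{n-1})'(a)$ is positive if and only if an even number of them are equal to~$R$.
By Theorem~\ref{t:trans}, we have $k_N(a')<k_N(a)<k_N(a'')$ for all $a'<a<a''$ close to~$a$.
Hence $k_N$ is non-decreasing for each~$N$.
So the kneading sequence is non-decreasing, and it takes each finite value at most once.

The kneading sequence is $LL\cdots$ for $a<c$ and $RLL\cdots$ for $a=1$, and these are the smallest and the largest kneading sequence of a unimodal map.
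By the intermediate value theorem of \cite[Section~12]{MT}, a family that is continuous in the $C^1$ topology realizes all kneading sequences between two realized ones.
Thus each finite kneading sequence occurs exactly once.

To count laps, fix a sequence of $k\ge0$ branches.
Set $x_0(a)=c$, and let $x_i(a)$ be the preimage of $x_{i-1}(a)$ under~$f_a$ on the $i$-th of these branches, as long as $x_{i-1}(a)\le a$.
Say that the sequence is \emph{realized} at~$a$ if $x_i(a)<a$ for all $0\le i\le k$.
This is an open condition on~$a$.
Suppose that it holds at~$a_0$, and that $a_1$ is the first parameter after~$a_0$ where it fails.
Let $i$ be minimal with $x_i(a_1)=a_1$.
Then $c$ has minimal period $i+1$ under~$f_{a_1}$, and $1-x_i'(a_1)>0$ by Theorem~\ref{t:trans} and~\eqref{e:trans}.
This is impossible because $a-x_i(a)>0$ on $[a_0,a_1)$.
Hence a realized sequence stays realized when $a$ increases.

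The number of points that reach~$c$ for the first time after $k+1$ steps is twice the number of realized sequences of length~$k$.
Therefore, the number $L_N(a)$ of laps of~$f_a^N$ is non-decreasing in~$a$.
The same holds for the entropy, which is $\lim_{N\to\infty}\frac1N\log L_N(a)$ by Misiurewicz and Szlenk~\cite{MS}.

\section{Proof of Theorem~\ref{t:conn}}
Let $\mathcal{B}=\mathcal{U}\cap\mathcal{E}$.
The map $(f,a)\mapsto f_a$ given by \eqref{e:fam1} is a homeomorphism from $\mathcal{B}\times(0,1]$ onto~$\mathcal{U}$.
The map $f\mapsto(\varphi_0,\varphi_1)$ is a homeomorphism from~$\mathcal{B}$ onto a convex subset of $C([0,1])^2$.
Indeed, the half-plane conditions, the boundary conditions $\varphi_0(0)=0$, $\varphi_1(0)=1$, $\varphi_0(1)=\varphi_1(1)$, $|\varphi_i'(1-)|=\infty$, and the property of having order~$\ell$ are all preserved by convex combinations.
Hence $\mathcal{B}$ is contractible.

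Let $w$ be a finite kneading sequence, of length~$n$.
By Theorem~\ref{t:mono}, it occurs for a unique parameter $a_w(f)$, for each $f\in\mathcal{B}$.
By Theorem~\ref{t:trans}, $f_a^n(c)-c$ changes sign on every small interval around $a_w(f)$, while the first $n-1$ letters stay the same.
Both properties persist under small perturbations of~$f$, thus $a_w$ is continuous.
The maps with kneading sequence~$w$ correspond to the graph of~$a_w$, which is contractible.

Let $h(f,a)$ be the entropy of~$f_a$.
By~\cite{MT}, it depends only on the kneading sequence, and it is continuous in~$a$ for fixed~$f$.
It is non-decreasing in~$a$, with $h(f,a)=0$ for $a\le c$ and $h(f,1)=\log2$.
Suppose that $h(f,a)<h_0\le\log2$.
Then there are $a''>a'>a$ with $h(f,a')<h(f,a'')<h_0$.
The kneading sequence is not constant on $[a',a'']$, so this interval contains some~$a_w(f)$.
For $(\tilde f,\tilde a)$ close to $(f,a)$, we have $\tilde a<a_w(\tilde f)$, thus
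\[
h(\tilde f,\tilde a)\le h(\tilde f,a_w(\tilde f))=h(f,a_w(f))<h_0.
\]
In the same way, the set where $h>h_0$ is open for each $h_0\ge0$.
Hence the level set $Z=h^{-1}(h_0)$ is closed for each $h_0\in[0,\log2]$, and its fibres over~$\mathcal{B}$ are non-empty intervals.

If $h_0=0$, then each fibre meets the connected subset of~$Z$ given by $a=c$, so $Z$ is connected.
If $h_0>0$, then the fibre over~$f$ lies in $[c,1]$, with $c>0$ depending continuously on~$f$, and the projection from~$Z$ to~$\mathcal{B}$ is a closed map.
A~partition of~$Z$ into two non-empty closed sets cannot split a fibre, so it would project to such a partition of~$\mathcal{B}$.
Since $\mathcal{B}$ is connected, $Z$ is connected too.

\end{document}
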